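\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\calA{\mathcal{A}}
\def\calE{\mathcal{E}}
\def\calH{\mathcal{H}}
\def\calL{\mathcal{L}}
\def\calN{\mathcal{N}}
\def\calQ{\mathcal{Q}}
\def\calT{\mathcal{T}}
\def\hr{\hat{\rho}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\numberwithin{equation}{section}

\begin{document}
\title[Type II blow-up below dimension $10$]{Type II blow-up\\ for exponential and super-exponential\\ Gel'fand problems in every dimension $N\ge 4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For exponential and super-exponential nonlinearities $f$, the dimension $N=10$ separates two kinds of bifurcation diagrams in the ball. For $3\le N\le 9$, the oscillation behind the diagram forces radially decreasing solutions of $\partial_tu=\Delta u+\lambda f(u)$ to blow up no faster than the associated ODE.
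We show that this rigidity is lost without radial symmetry.
In every smooth bounded domain of dimension $N\ge 4$ we construct positive solutions with single-point type II blow-up.
Their maximum $M(t)$ satisfies $\int_{M(t)}^\infty\di s/f(s)=(T-t)^{\gamma+o(1)}$, and the exponents $\gamma$ obtained are dense in $(1,2)$.
No scale invariance is assumed.
The result covers $e^u$, $\exp((u+1)^p)$ and iterated exponentials, as well as nonlinearities of growth rate $p>(N+1)/(N-3)$.
The singularity is produced by a moving peak which, in each cross section, rises along a self-similar solution and then collapses.
\end{abstract}

\maketitle

\section{\bf Introduction and main theorems}
Let $\Omega\subset\R^N$ be a bounded domain with smooth boundary, and let $\lambda>0$.
This paper concerns the blow-up rate for the parabolic Gel'fand problem
\begin{equation}\label{PP}
\begin{cases}
\partial_tu=\Delta u+\lambda f(u) & \text{for}\ x\in\Omega,\ t>0,\\
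u=0 & \text{for}\ x\in\partial\Omega,\ t>0,\\
u(x,0)=u_0(x)\ge 0 & \text{for}\ x\in\Omega.
\end{cases}
\end{equation}
The function $f\in C^1[0,\infty)$ is nonnegative. For large $u$, it is smooth and satisfies
\begin{equation}\label{f}
f(u)>0,\quad f'(u)>0,\quad f''(u)>0,\quad F(u)=\int_u^\infty\frac{\di s}{f(s)}<\infty.
\end{equation}
We also require that the limit
\begin{equation}\label{q}
q=\lim_{u\to\infty}\frac{f'(u)^2}{f(u)f''(u)}
\end{equation}
exists, and that the higher derivatives have their natural size:
\begin{equation}\label{fj}
f^{(j)}(u)=O\left(f'(u)^j/f(u)^{j-1}\right)\quad\text{as}\ u\to\infty,\quad\text{for each}\ j\ge3.
\end{equation}
Then $q\ge1$ and $f'(u)F(u)\to q$; see \cite{FI18,M18}.
The power $u^p$ has $q=p/(p-1)$, whereas $q=1$ for
\begin{equation}\label{model}
f(u)=e^u,\qquad f(u)=\exp((u+1)^p)\ \ (p>1),\qquad f(u)=\exp(\cdots\exp(u)\cdots).
\end{equation}

A solution of the ODE $u'=\lambda f(u)$ with blow-up time $T$ satisfies $F(u)=\lambda(T-t)$.
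Accordingly, the blow-up of a solution of \eqref{PP} at a finite time $T$ is said to be of
\begin{itemize}
\item {\bf type I}, if $\liminf_{t\to T}F(\|u(t)\|_{L^\infty})/(T-t)>0$;
\item {\bf type II}, otherwise.
\end{itemize}
A basic problem is to decide for which $f$ and $N$ type II blow-up can occur.

In the radial class, this problem is closely tied to the bifurcation diagram of the stationary problem in a ball.
For $f(u)=e^u$, the solution curve turns infinitely many times if $3\le N\le9$, and it is monotone if $N\ge10$ \cite{JL72}.
The other nonlinearities in \eqref{model} behave in the same way.
This was shown in \cite{M18} for $3\le N\le 9$, in \cite{MN24} for $N\ge11$, and by Kumagai and Miyamoto \cite{KM26} in the borderline dimension $N=10$.
The last paper also proves that monotonicity of the curve is equivalent to blow-up in infinite time for the solution of \eqref{PP} with $u_0=0$, where $\lambda$ is the parameter of the singular steady state.

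When the curve oscillates, the regular steady states cross the singular one arbitrarily often.
Since the intersection number of two radial solutions cannot increase in time, this restricts the radial dynamics severely.
The following result of Fujishima and Kan \cite{FK24} extends earlier theorems for $u^p$ \cite{MM04} and for $e^u$ \cite{FP08}.
\begin{proposition}\label{S1P1}
Let $\Omega$ be a ball, $N\ge3$, and let $f$ be smooth and positive on $[0,\infty)$ and satisfy \eqref{f} and \eqref{q}. Suppose that
$$
\frac{N-2\sqrt{N-1}}{4}<q<\frac{N+2}{4},
$$
which means $3\le N\le9$ when $q=1$.
If $u_0$ is bounded, radial and nonincreasing, then the solution of \eqref{PP} is either global and bounded, or its blow-up is of type I.
\end{proposition}

Intersection numbers are not available without symmetry, and one would like to know whether the dimension $10$ still governs the blow-up rate.
Most of the earlier work deals with $f(u)=u^p$, for which the above range is $p_S<p<p_{JL}$. Here $p_S=\frac{N+2}{N-2}$, and $p_{JL}$ is the Joseph--Lundgren exponent, which is infinite for $N\le10$.
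\begin{itemize}
\item For $p<p_S$ and convex $\Omega$, blow-up is of type I \cite{GK87}.
\item For $p\ge p_{JL}$, radial type II solutions exist \cite{HV94,S18}. Nonradial ones were constructed in parts of this range in \cite{C17,CMR20}.
\item For $p_S<p<p_{JL}$, nonradial type II solutions have been found for two particular exponents, each of which is the Sobolev exponent of a lower dimension. These are $p=\frac{N+1}{N-3}$, with $N\ge7$ and special domains \cite{DMW21}, and $p=3$, with concentration along a shrinking sphere \cite{DLMWZ20,DMWZ26}.
\end{itemize}
In all these constructions the peak is a rescaled steady state.
We have found no type II solution in the literature for any of the nonlinearities \eqref{model} in the dimensions $3\le N\le 9$.

Our main result shows that the type I conclusion of Proposition~\ref{S1P1} fails for nonradial data as soon as $f$ is supercritical in dimension $N-1$.
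\begin{theorem}\label{T1}
Assume \eqref{f}--\eqref{fj} and
\begin{equation}\label{range}
q<\frac{N+1}{4}.
\end{equation}
There is a number $\mu>0$, depending only on $q$, with the following property.
Let $\gamma\in(1,2)$ be such that $\mu\gamma$ is rational, and let $\lambda>0$ and $x_0\in\Omega$.
Then, for every sufficiently small $T>0$, there is a nonnegative $u_0\in C_c^\infty(\Omega)$ such that the solution of \eqref{PP} blows up at time $T$, only at $x_0$, and
\begin{equation}\label{rate}
F\left(\|u(t)\|_{L^\infty(\Omega)}\right)=(T-t)^{\gamma+o(1)}\quad\text{as}\ t\to T.
\end{equation}
In particular, the blow-up is of type II.
Moreover, $F(u(x_0+\sqrt{T-t}\,Y,t))/(T-t)$ converges, locally uniformly in $Y\in\R^N$, to a smooth positive function.
\end{theorem}
By the last assertion, these solutions look like type I solutions in the parabolic region around $x_0$.
This is in contrast with radial type II blow-up for supercritical powers, where the limit in that region is the singular steady state \cite{MM09}.

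When $q=1$, condition \eqref{range} reads $N\ge4$.
\begin{corollary}\label{C1}
Let $N\ge4$, and let $f$ be one of the functions \eqref{model}.
There is a dense subset of $(1,2)$, independent of $f$, $N$, $\Omega$ and $\lambda$, such that for each $\gamma$ in this set \eqref{PP} has a type II solution with
$$
f\left(\|u(t)\|_{L^\infty(\Omega)}\right)=(T-t)^{-\gamma+o(1)}.
$$
\end{corollary}
\begin{corollary}\label{C2}
Let $N\ge4$, $p>\frac{N+1}{N-3}$, and $f(u)=u^p$ or $(u+1)^p$.
For a dense set of $\gamma\in(1,2)$, \eqref{PP} has a type II solution with
$\|u(t)\|_{L^\infty(\Omega)}=(T-t)^{-\frac{\gamma}{p-1}+o(1)}$.
\end{corollary}
We do not settle the remaining supercritical range $\frac{N+1}{4}\le q<\frac{N+2}{4}$, which for $q=1$ is the single dimension $N=3$.
Nor do we know whether exponents $\gamma\ge2$ occur in the range of Proposition~\ref{S1P1}.

\bigskip
Let us describe the mechanism and the main difficulties. We place the blow-up at $(x,t)=(0,0)$ and write $x=(\bar x,z)\in\R^d\times\R^{N-d}$, where $d$ is the lowest dimension in which $f$ is supercritical.
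The bifurcation curve oscillates in dimension $d$, and we use this oscillation to obtain a $d$-dimensional solution $S$ with type I blow-up whose final profile lies below the singular steady state.
If $S$ is lowered by $\e$, the resulting solution $H(\bar x,t,\e)$ does not blow up.
It rises until $F(H)$ is about $\e^{1/\mu}$, where $\mu$ is the instability exponent of $S$, and then it decays.
Our solution is close to
\begin{equation}\label{ansatz}
H\left(\bar x,\ t+|z|^{2m},\ |z|^{2k}\right),\qquad \frac km=\mu\gamma.
\end{equation}
Thus the cross section at $z\neq0$ reaches its peak near $t=-|z|^{2m}$, with $F$ about $|t|^\gamma$.
The peaks travel toward $z=0$, and they are much higher than the type I rate allows.

The error of \eqref{ansatz} is the diffusion in $z$. It is relatively small at the peak when $\gamma<2-1/m$, but it is amplified by the same instability that creates the peak.
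We therefore correct \eqref{ansatz} to arbitrarily high order, first before the peak and then across it.
A second difficulty is the lack of scale invariance: for $\exp((u+1)^p)$ the equation approaches its scaling limit only at a logarithmic rate.
For this reason $S$ and $H$ have to be exact solutions for the given $f$, and we need a nondegenerate self-similar profile to construct them.

Several ideas come from earlier work.
The use of $F(u)$ in place of scaling follows \cite{FI18,M18}.
Nonconstant self-similar profiles were found in \cite{ET87,L88,BQ89}, and our matching argument is close to those of \cite{BQ89,CRS19}.
Solutions that peak and then decay go back to \cite{LT93,GV97}; see also the homoclinic orbits of \cite{FY11}.
Merle, Rapha\"el and Szeftel \cite{MRS20} used a three-dimensional profile with a $z$-dependent blow-up time, together with an expansion in powers of $z$, to construct anisotropic solutions in $\R^4$.
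In their work the cross sections with $z\ne0$ lag behind, and the blow-up is of type I.
The geometry of \eqref{ansatz} resembles that of the degenerate neckpinches of mean curvature flow \cite{AV97}.

Section~2 contains the self-similar profile and a criterion for the existence of an exact solution near an approximate one.
The solutions $S$ and $H$ are built in Section~3, and the approximate solution in Section~4.
Theorem~\ref{T1} is proved in Section~5, and the corollaries in Section~6.

\section{{\bf Preliminaries}}
From now on we assume \eqref{f}--\eqref{fj} and \eqref{range}.
These conditions are unchanged if $f$ is multiplied by a positive constant, so we take $\lambda=1$.
We also take $x_0=0$, move the blow-up time to $t=0$, and set $f(u)=f(0)$ for $u<0$.

The phrase \emph{near the origin} refers to a small neighborhood of the origin in all the variables involved, which may shrink finitely many times.
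We write $\langle y\rangle=(1+|y|^2)^{1/2}$, and $g\asymp h$ if $g/h$ lies between two positive constants.
The notation $g=O^*(\rho^\sigma)$ means that $g=O(\rho^{\sigma-\eta})$ for every $\eta>0$.

\subsection{The nonlinearity}
Let
$$
\beta=q-1\ge0,\qquad \Lambda(u)=f(u)F(u).
$$
Then $(\log F)'=-1/\Lambda$ and $\Lambda'=f'F-1\to\beta$. Hence, as $u\to\infty$,
\begin{equation}\label{size}
\Lambda=F^{-\beta+o(1)},\qquad u=O^*(F^{-\beta}),\qquad |f^{(j)}|\le C_jF^{-1}\Lambda^{1-j}\quad(j\ge0),
\end{equation}
and there is $c>0$ such that, for large $u$,
\begin{equation}\label{pert}
\left|\log\frac{F(u+\psi)}{F(u)}\right|\le\frac{2|\psi|}{\Lambda(u)}\quad\text{if}\ |\psi|\le c\Lambda(u).
\end{equation}
If $u=F^{-1}(G)$ for a small positive function $G(x,t)$, then
\begin{equation}\label{Geq}
\partial_tu-\Delta u-f(u)=f(u)\left(\Delta G-\partial_tG-1-f'(u)|\nabla G|^2\right),
\end{equation}
and $f'(u)=(q+o(1))/G$ as $G\to0$.

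\begin{remark}[Scaled interior estimates]\label{R1}
Suppose that $\partial_tu=\Delta u+f(u)$ and $r/\Gamma\le F(u)\le\Gamma r$ in a backward parabolic cylinder of radius comparable to $\sqrt r$, in which $u$ is large.
Rescale the cylinder to unit size and multiply $u$ by $r^\beta$.
By \eqref{size}, the new solution, and each derivative of the new nonlinearity on its range, are $O(\Gamma^Cr^{-\eta})$ for every $\eta>0$.
Iterating the $L^p$ and Schauder estimates for the heat operator multiplies only finitely many such bounds.
Therefore
$$
\partial_t^i\nabla^lu=O\left(\Gamma^Cr^{-\beta-i-l/2-\eta}\right)
$$
in the cylinder of half the radius, where $C$ depends only on $i$, $l$ and $q$.
The same argument applies to linear equations. Each $\partial_t$ costs $r^{-1}$ and each $\nabla$ costs $r^{-1/2}$, up to a factor that is polynomial in the rescaled bounds for the potential, provided that the source term obeys the corresponding bounds.
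\end{remark}

\subsection{Self-similar profile}
Let $d$ be the integer for which
$$
D=d+2-4q\in(0,1],\qquad\text{and let}\quad\kappa=2d-4q.
$$
By $q\ge1$ and \eqref{range}, we have $3\le d\le N-1$. Hence $\kappa>1$ and $D^2<4\kappa$.
When $q=1$, we have $d=3$.
The function
\begin{equation}\label{G}
G(x,t)=|t|e^{-w(|x|/\sqrt{|t|})},\qquad x\in\R^d,\ t<0,
\end{equation}
solves the limit equation $\Delta G-\partial_tG-1-q|\nabla G|^2/G=0$ if
\begin{equation}\label{w}
w''+\left(\frac{d-1}{r}-\frac r2\right)w'+\beta w'^2+e^w-1=0,\qquad w'(0)=0.
\end{equation}
For $n\ge d$ and $Y\in\R^n$, let $\bar Y$ denote the first $d$ coordinates of $Y$, and put
$$
\calA_n=\Delta-\tfrac12Y\cdot\nabla+V(Y),\qquad V(Y)=qe^{w(|\bar Y|)}.
$$
If $w$ is bounded above, then $\calA_n$ is self-adjoint and bounded above in $L^2(\R^n,e^{-|Y|^2/4}\di Y)$, and its resolvent is compact.
A \emph{radial eigenvalue} of $\calA_d$ is one with a radial eigenfunction.

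\begin{lemma}\label{S2L1}
Equation \eqref{w} has a global solution such that, as $r\to\infty$,
\begin{equation}\label{a}
rw'(r)\to-2\quad\text{and}\quad r^{-2}e^{-w(r)}\to a\in(1/\kappa,\infty),
\end{equation}
and such that $\beta$ is not a radial eigenvalue of $\calA_d$.
\end{lemma}
\begin{proof}
Let $X=w+\log(r^2/\kappa)$ and $Z=\int_0^Xe^{\beta s}\di s$, and denote $r\frac{d}{dr}$ by a dot.
Then \eqref{w} becomes
\begin{equation}\label{Z}
\ddot Z+\left(D-\frac{r^2}{2}\right)\dot Z+h(Z)=0,\qquad h(Z)=\kappa e^{\beta X}(e^X-1)=\kappa Z+O(Z^2).
\end{equation}
Put $\varpi=-\frac D2+i\sqrt{\kappa-D^2/4}$, and use $\Xi=\dot Z-\bar\varpi Z\in\mathbb{C}$ as the coordinate in the phase plane.

\emph{Step 1: solutions regular at $r=0$.}
Consider the solution with $w(0)=\alpha$, and let $\Xi_\alpha=\partial_\alpha\Xi$. As long as $|\Xi|$ is small,
\begin{equation}\label{Xi}
\dot\Xi=\left(\varpi+O(r^2+|\Xi|)\right)\Xi,\qquad
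\dot\Xi_\alpha=\left(\varpi+O(r^2+|\Xi|)\right)\Xi_\alpha.
\end{equation}
We have $w(r)=\alpha+\tilde w(e^{\alpha/2}r;e^{-\alpha})$, where $\tilde w(\cdot;\e)$ solves
$$
\tilde w''+\left(\frac{d-1}{r}-\frac{\e r}2\right)\tilde w'+\beta\tilde w'^2+e^{\tilde w}-\e=0,\qquad\tilde w(0)=\tilde w'(0)=0,
$$
and depends smoothly on $\e\ge0$.
For $\e=0$ we obtain, after a change of the unknown, the regular steady state for $e^u$ or for $u^{q/(q-1)}$ in the supercritical dimension $d$.
Its orbit $\Xi^0(r)\neq0$ solves \eqref{Z} without the term $r^2/2$, and it tends to $0$ as $r\to\infty$ \cite{JL72}.
Hence $\dot\Xi^0/\Xi^0\to\varpi$.

At $r=Re^{-\alpha/2}$ we have $\Xi\to\Xi^0(R)$ and $\Xi_\alpha\to\frac12\dot\Xi^0(R)$ as $\alpha\to\infty$.
Take $R$ large and $r_0$ small.
By \eqref{Xi}, $r^{D/4}|\Xi|$ decreases on $[Re^{-\alpha/2},r_0]$, so that $\log(\Xi_\alpha/\Xi)$ varies there by $O(r_0^2+|\Xi^0(R)|)$.
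We can thus fix $r_0$ so that $\partial_\alpha\log\Xi(r_0)$ is as close to $\varpi/2$ as we wish for all large $\alpha$.
In particular, $|\Xi(r_0)|\to0$ as $\alpha\to\infty$, $\partial_\alpha\log|\Xi(r_0)|$ is bounded, and $\partial_\alpha\arg\Xi(r_0)\ge c>0$.

\emph{Step 2: solutions bounded at infinity.}
For small $|\zeta|$, consider
$$
Z(r)=\zeta-\int_r^\infty\dot Z(s)\frac{\di s}{s},\qquad
\dot Z(r)=r^{-D}e^{r^2/4}\int_r^\infty s^{D-1}e^{-s^2/4}h(Z(s))\di s.
$$
The last expression is $O(r^{-2}\sup|h(Z)|)$, so the contraction principle applies on a half-line $r\ge R_1$.
Continuing backward to $r_0$, we get a $C^1$ family of solutions of \eqref{Z}, vanishing for $\zeta=0$, with $Z\to\zeta$, $\dot Z\to0$ and $\partial_\zeta Z\to1$ as $r\to\infty$.
Their values $\Xi(r_0)$ form a regular $C^1$ curve through $0$.
Near $0$, the half with $\zeta<0$ is a graph $\arg\Xi=\chi(|\Xi|)$, where $s\chi'(s)\to0$ as $s\to0$.

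\emph{Step 3: matching.}
Along the spiral of Step 1, the $\alpha$-derivative of $\arg\Xi-\chi(|\Xi|)$ is at least $c/2$ for large $\alpha$.
Hence the spiral meets this half-curve transversally.
The corresponding $w$ is global, and \eqref{a} holds because $e^{-w}=r^2e^{-X}/\kappa$ and $\zeta<0$.

By transversality, the Wronskian of $\partial_\alpha Z$ and $\partial_\zeta Z$ is a nonzero multiple of $r^{-D}e^{r^2/4}$.
Thus $|\partial_\alpha Z|\ge e^{r^2/5}$ for large $r$.
A direct computation gives
\begin{equation}\label{conj}
e^{-\beta w}(\calA_d-\beta)(e^{\beta w}\varphi)=\Delta\varphi-\tfrac12Y\cdot\nabla\varphi+2\beta\nabla w\cdot\nabla\varphi+e^w\varphi,
\end{equation}
which is the linearization of \eqref{w}.
So every regular radial solution of $\calA_d\varphi=\beta\varphi$ is a multiple of $e^{\beta w}\partial_\alpha w=(\kappa/r^2)^\beta\partial_\alpha Z$. This function is not in the weighted $L^2$ space.
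\end{proof}

We fix this $w$, which depends only on $q$, and \emph{define $\mu$ so that $\beta+\mu$ is the largest eigenvalue of $\calA_d$}.
Taking $\varphi=1$ in \eqref{conj}, we see that $\mu>0$.

\subsection{From approximate to exact solutions}
Let $n\ge d$, and let $\Omega\subset\R^n$ be a smooth bounded domain containing $0$.
Let $\Psi>0$ be smooth on $\overline\Omega\times[-t_1,0)$, and let $\calN(x,t,\psi)$ be locally Lipschitz on the set where $|\psi|\le\Psi(x,t)$.
We put $Y=x/\sqrt{|t|}$.
The proof of the next result uses a finite-dimensional topological argument of the kind employed in \cite{BK94}.

\begin{proposition}\label{S2P1}
Let $\omega>0$ be smooth and satisfy $r\omega'(r)/\omega(r)\to\sigma$ as $r\to0^+$, where $-\sigma$ is not an eigenvalue of $\calA_n$.
Assume the following for $|\psi|\le\Psi$.
\begin{itemize}
\item[(a)] There is $R$ such that $\partial_t\Psi-\Delta\Psi\ge|\calN|$ for $|Y|\ge R$.
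\item[(b)] $\Psi+|t\calN|\le C\omega(|t|)\langle Y\rangle^C$, and $\Psi/\omega(|t|)$ stays away from $0$ as $t\to0$ on bounded sets of $Y$.
\item[(c)] $|t|\calN-V(Y)\psi=o(\omega(|t|))$ as $t\to0$, uniformly on bounded sets of $Y$.
\end{itemize}
Then, for every small $T>0$, the equation $\partial_t\psi=\Delta\psi+\calN(x,t,\psi)$ has a solution in $\Omega\times[-T,0)$ that vanishes on $\partial\Omega$ and satisfies $|\psi|\le\Psi$.
Its initial value is smooth and supported in $\{|x|\le C\sqrt T\}$.

If $n=d$, $\Omega$ is a ball centered at $0$, and $\Psi$ and $\calN$ are radial, it suffices that $-\sigma$ is not a radial eigenvalue, and $\psi$ can be taken radial.
\end{proposition}
\begin{proof}
In the radial case we work with radial functions throughout.
Let $\Pi$ be the orthogonal projection onto the finite-dimensional space $E$ spanned by the eigenfunctions of $\calA_n$ with eigenvalue greater than $-\sigma$.
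By density, there is a linear map $I:E\to C_c^\infty(\R^n)$ with $\Pi I=\mathrm{id}$.
We enlarge $R$ so that all functions in $I(E)$ are supported in $\{|Y|<R\}$.

Let $\hat\psi=\max\{-\Psi,\min\{\psi,\Psi\}\}$ and $\tilde V=V+\sigma-|t|\omega'(|t|)/\omega(|t|)$.
For $v\in E$ with $\|v\|\le1$, solve
\begin{equation}\label{trunc}
\partial_t\psi=\Delta\psi+\calN(x,t,\hat\psi)+|t|^{-1}\tilde V(\psi-\hat\psi),\qquad\psi(x,-T)=\omega(T)(Iv)(x/\sqrt T),
\end{equation}
with zero boundary values.
The reaction term is bounded by $C|\psi|/|t|+C|t|^{-C}$.
Hence $\psi$ exists for all $t<0$, and $|\psi|\le C|t|^{-C}$, uniformly in $v$ and $T$.
Fix $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $0$.
The initial value vanishes near the support of $\nabla\chi$, so $|\nabla\psi|\le C|t|^{-C}$ on that support.

In the variables $Y$ and $s=-\log|t|$, the function $\varphi=\chi\psi/\omega(|t|)$ satisfies
$$
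\partial_s\varphi=(\calA_n+\sigma)\varphi+g,\qquad
\omega g=\chi\left(|t|\calN(x,t,\hat\psi)-\tilde V\hat\psi\right)-|t|\left(2\nabla\chi\cdot\nabla\psi+\psi\Delta\chi\right).
$$
By (b) and (c), the first part of $g$ is $O(\langle Y\rangle^C)$ and tends to $0$ locally uniformly.
The second part is $O(e^{Cs})$ and is supported in $\{|Y|\ge ce^{s/2}\}$.
Thus, for $s\ge s_0=-\log T$, both the weighted $L^2$ norm of $g$ and its supremum on $\{|Y|\le2R\}$ are bounded by a number $\eta(T)$ that is independent of $v$ and tends to $0$ with $T$.

For small $T$, the map
$$
v\mapsto-\int_{s_0}^\infty e^{-(s-s_0)(\calA_n+\sigma)}\Pi g(s)\di s
$$
sends the unit ball of $E$ continuously into the ball of radius $C\eta(T)\le1$. It has a fixed point by Brouwer's theorem.
For this $v$,
$$
\Pi\varphi(s)=-\int_s^\infty e^{-(s'-s)(\calA_n+\sigma)}\Pi g(s')\di s'=O(\eta(T)).
$$
On $E^\perp$ the operator $\calA_n+\sigma$ is negative definite, so $\|\varphi(s)\|\le C\eta(T)$ for all $s\ge s_0$.
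Local parabolic estimates give $|\varphi|\le C\eta(T)$ for $|Y|\le R$. By (b), $|\psi|\le\Psi$ there if $T$ is small.
For $|Y|\ge R$, the functions $\Psi$ and $-\Psi$ are a supersolution and a subsolution of \eqref{trunc} by (a).
The comparison principle yields $|\psi|\le\Psi$ everywhere, and hence $\hat\psi=\psi$.
\end{proof}

\section{{\bf Peaking solutions in dimension $d$}}
In this section $x\in\R^d$, all functions are radial in $x$, and
$$
\rho=|t|+|x|^2.
$$
By \eqref{a}, the function \eqref{G} satisfies $G\asymp\rho$, $|\nabla G|^2\le CG$ and $G(x,0^-)=a|x|^2$.
Let $\calH_\sigma$ be the class of smooth functions $g$, defined for $t<0$ near the origin, such that $\partial_t^i\nabla^lg=O^*(\rho^{\sigma-i-l/2})$ for all $i,l\ge0$.

\begin{lemma}\label{S3L1}
(i) There is a solution $S\in\calH_{-\beta}$ of $\partial_tS=\Delta S+f(S)$ such that $F(S)/G\to1$ as $\rho\to0$.\\
(ii) If $-\sigma$ is not an eigenvalue of $\calA_d$ and $g\in\calH_{\sigma-1}$, then the equation $\partial_t\psi-\Delta\psi-f'(S)\psi=g$ has a solution $\psi\in\calH_\sigma$.
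\end{lemma}
\begin{proof}
Call a smooth $\omega>0$ a weight of index $\sigma$ if $r\omega'/\omega\to\sigma$ and $r^2\omega''/\omega=O(1)$ as $r\to0$.
Any function that is $O^*(1)$ is $o(\omega_0(\rho))$ for some weight $\omega_0$ of index $0$, and we may require $\omega_0\to0$ if the function tends to $0$.
Indeed, one takes $\log\omega_0$ piecewise linear in $\log r$, with slopes tending to $0$ at a suitable speed, and mollifies.

Given a weight $\omega$ and $L\ge1$, let $\Psi=\omega(\rho)e^{-L|t|/\rho}$.
Since $\partial_t(-|t|/\rho)=|x|^2/\rho^2$ and $|t|/\rho=\langle Y\rangle^{-2}$, we have
$$
\partial_t\Psi-\Delta\Psi\ge\left(\frac L2-C\right)\frac\Psi\rho\quad\text{and}\quad\Psi\ge\frac{\omega(\rho)}{e}\qquad\text{for}\ |Y|^2\ge L,
$$
with $C$ independent of $L$.
Hence (a) and (b) of Proposition~\ref{S2P1} hold in a small ball, for large $L$, whenever
\begin{equation}\label{Nb}
|\calN|\le C\omega(\rho)/\rho\quad\text{for}\ |\psi|\le\omega(\rho).
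\end{equation}

(i) Let $S_0=F^{-1}(G)$.
The function $\Lambda_0(r)=\Lambda(F^{-1}(r))$ is a weight of index $-\beta$, because $r\Lambda_0'/\Lambda_0=-\Lambda'$ and $\Lambda\Lambda''$ is bounded.
By \eqref{Geq},
$$
g_0=\Delta S_0+f(S_0)-\partial_tS_0=o(\Lambda_0(\rho)/\rho).
$$
Choose a weight $\omega$ of index $-\beta$ with $\omega=o(\Lambda_0)$ and $g_0=o(\omega(\rho)/\rho)$.
By \eqref{pert}, $f'(S_0+\psi)=(q+o(1))/G$ for $|\psi|\le\omega(\rho)$.
Thus $\calN=f(S_0+\psi)-f(S_0)+g_0$ satisfies \eqref{Nb} and (c).
In view of Lemma~\ref{S2L1}, Proposition~\ref{S2P1} provides $S=S_0+\psi$.
The bounds on its derivatives follow from Remark~\ref{R1}.

(ii) Choose a weight $\omega$ of index $\sigma$ with $g=o(\omega(\rho)/\rho)$, and argue in the same way with $\calN=f'(S)\psi+g$.
\end{proof}

The solution $S$ extends smoothly to $t=0$ for $x\ne0$, and $F(S(x,0))=(a+o(1))|x|^2$.
Fix $a_1,a_2$ and $c_0\in(0,1)$ such that
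$$
\frac1\kappa<a_2<a_1<a,\qquad(1-c_0)(\kappa a_2-c_0)>1,\qquad c_0\le\min\left\{1-\frac{a_2}{a_1},\frac{a_1-a_2}{2}\right\}.
$$
Then fix a small $r_1>0$, so that in particular $F(S(x,0))\ge a_1|x|^2$ for $0<|x|\le r_1$. Let $\calQ=\{|x|<r_1,\ |t|<r_1^2\}$.
For small $\e\ge0$, we define $H(x,t,\e)$ by
\begin{equation}\label{H}
\begin{cases}
\partial_tH=\Delta H+f(H)&\text{in}\ \calQ,\\
H=S(x,\min\{t,0\})-\e&\text{on the parabolic boundary of}\ \calQ.
\end{cases}
\end{equation}
It exists at least for $t<0$, where $H\le S$, with equality if $\e=0$. It depends smoothly on $\e$ wherever it exists.
Since $H$ is bounded below by the minimum of its data, it takes values in the range where \eqref{f} holds.
We set
$$
\calL=\partial_t-\Delta-f'(H),\qquad\ell=\e^{1/\mu},\qquad\hr=\rho+\ell,\qquad\tau=|t|+\ell.
$$
For a small parameter $\delta>0$, we also set
$$
\ell_+=\ell^{1-\delta},\qquad\ell_-=\ell^{1+\delta}.
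$$
\emph{In a factor of the form $\ell^{\pm C\delta}$, the constant $C$ is always independent of $\delta$.}
It may depend on the number of derivatives being estimated. The constants implicit in $O$ may depend on $\delta$.

\begin{proposition}\label{S3P1}
There is $C_0$ such that the following hold for each small $\delta>0$, if $\e$ is sufficiently small depending on $\delta$.
In (ii)--(iv) we assume $\e>0$.\\
(i) In $\{t<-\ell_+\}$ we have $F(H)/F(S)\to1$ uniformly as $\e\to0$, and, near the origin,
$$
\partial_\e^j\partial_t^i\nabla^lH=O^*(\rho^{-\beta-j\mu-i-l/2}).
$$
(ii) $H$ exists in all of $\calQ$, and $C_0^{-1}(\rho+\ell_-)\le F(H)\le C_0(\rho+\ell_+)$.\\
(iii) Let $\calQ'\subset\calQ\cap\{t>-4\ell_+\}$ be a cylinder. If $|\calL\psi|\le\tau^{-1}\hr^{-\beta}$ in $\calQ'$ and $|\psi|\le\hr^{-\beta}$ on its parabolic boundary, then $|\psi|\le\ell^{-C\delta}\hr^{-\beta}$ in $\calQ'$.\\
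(iv) Near the origin, $(\e\partial_\e)^j\partial_t^i\nabla^lH=O(\ell^{-C\delta}\hr^{-\beta-i-l/2})$.
\end{proposition}
\begin{proof}
\emph{Step 1: before the peak.}
For $\sigma>\beta+\mu$, the function $\varphi=(\sigma-\calA_d)^{-1}\langle Y\rangle^{-2\sigma-2}$ is positive.
If $L$ is large, then $(\sigma-\calA_d)(|Y|^{-2\sigma}-L|Y|^{-2\sigma-2})\asymp|Y|^{-2\sigma-2}$ for large $|Y|$.
Since $V<\sigma$ there, the maximum principle in the weighted space gives $\varphi\asymp\langle Y\rangle^{-2\sigma}$.
Now $f'(S)=(1+o(1))V/|t|$ as $\rho\to0$.
Hence, for large $L'$, the function $\Phi=e^{L't}|t|^{-\sigma}\varphi(Y)$ satisfies
\begin{equation}\label{Phi}
\Phi\asymp\rho^{-\sigma},\qquad\partial_t\Phi-\Delta\Phi-f'(S)\Phi\ge c\rho^{-\sigma-1}\quad\text{in}\ \calQ\cap\{t<0\}.
\end{equation}
By convexity, $S-H$ and $\partial_\e H$ solve linear equations with potentials between $0$ and $f'(S)$.
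Comparison with $\Phi$, for every $\sigma>\beta+\mu$, gives
$$
\e\le S-H\le\e\,O^*(\rho^{-\beta-\mu}),\qquad\partial_\e H=O^*(\rho^{-\beta-\mu}).
$$
For $t\le-\ell_+$ it follows that $(S-H)/\Lambda(S)=O(\ell^{\mu\delta/2})$. Thus $F(H)/F(S)\to1$ by \eqref{pert}.

For $j\ge2$, $\partial_\e^jH$ has zero data, and $\calL\partial_\e^jH$ is a sum of terms
\begin{equation}\label{Faa}
f^{(i)}(H)\,\partial_\e^{j_1}H\cdots\partial_\e^{j_i}H,\qquad i\ge2,\quad j_1,\dots,j_i\ge1,\quad j_1+\cdots+j_i=j.
\end{equation}
By induction and \eqref{size}, these are $O^*(\rho^{-\beta-j\mu-1})$ for $t\le-\ell_+$.
Then \eqref{Phi} gives $\partial_\e^jH=O^*(\rho^{-\beta-j\mu})$ in that part of $\calQ$, and (i) follows from Remark~\ref{R1}.

\emph{Step 2: the height of the peak.}
Let $\eta=\delta/(\mu+3)$ and $t_*=\ell^{1-\eta}$.
Choose $R\ge3$ so large that the principal Dirichlet eigenvalue of $\calA_d$ in $\{|Y|<R\}$ exceeds $\beta+\mu-\eta$. Let $\phi>0$ be the eigenfunction.
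By Step~1 with $\eta$ in place of $\delta$, the potential in the equation for $S-H$ is at least $(V-\eta)/|t|$ for $|Y|\le R$ and $-t_\eta\le t\le-t_*$, where $t_\eta>0$ is independent of $\e$.
In this region $|t|^{-\beta-\mu+2\eta}\phi(Y)$ is a subsolution. Since $S-H\ge\e=\ell^\mu$, we obtain
$$
S-H\ge c\,\ell^{(\mu+2)\eta}\,t_*^{-\beta}\quad\text{for}\ t=-t_*,\ |x|^2\le4t_*.
$$
As $S-H$ is positive and supercaloric, the same bound holds, with a smaller $c$, in $\calQ_*=\{|x|^2\le t_*,\ -t_*\le t<0\}$.
On the parabolic boundary of $\calQ_*$ we have $f(S)=t_*^{-1-\beta+o(1)}$, and hence
$$
F(H)-F(S)\ge\frac{S-H}{f(S)}\ge\ell^{1+(\mu+3)\eta}=\ell_-.
$$
Following \cite{BCMR96}, we compare $H$ with $F^{-1}(F(S)+\ell_-)$, which is a supersolution by \eqref{Geq} and the monotonicity of $f'$.
This gives $F(H)\ge F(S)+\ell_-$ in $\calQ_*$.
At the other points with $t<0$, we have $F(H)\ge F(S)\ge ct_*\ge\ell_-$. Therefore
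\begin{equation}\label{peak}
F(H)\ge\max\{F(S),\ell_-\}\quad\text{for}\ t<0.
\end{equation}

\emph{Step 3: after the peak.}
For $t\ge0$, let $G_+=a_2|x|^2+c_0(t+\ell_-)$.
Then $|\nabla G_+|^2\le4a_2G_+$.
By \eqref{Geq} and the choice of $c_0$, both $F^{-1}(G_+)$ and $\bar u=F^{-1}((1-c_0)G_+)$ are supersolutions if $r_1$ is small.
By \eqref{peak} and the choice of $c_0$, we have $F(H)\ge G_+$ for $t=0$ and for $|x|=r_1$.
Hence $H$ exists in $\calQ$, and $F(H)\ge G_+$ for $t\ge0$.
This proves the lower bound in (ii).

The upper bound holds for $t\le-\ell_+$ by Step 1.
For $t\ge-\ell_+$, it follows by comparing the subcaloric function $F(H)$ with $C(|x|^2+2d(t+2\ell_+))$.

\emph{Step 4: stability.}
For $-4\ell_+\le t\le0$, we have $f'(H)\le C/(|t|+\ell_-)$ with $C$ independent of $\delta$. Hence
$$
\Upsilon_-=\left(\frac{\ell_+}{|t|+\ell_-}\right)^{C_1}(\ell_++|x|^2)^{-\beta}
$$
satisfies $\calL\Upsilon_-\ge\Upsilon_-/\tau$ there, for a large $C_1$ independent of $\delta$.

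For $t\ge0$, let $\Upsilon_+=\bar u-H$.
By convexity $\calL\Upsilon_+\ge0$, so that
$$
\calL\left(\Upsilon_+\cdot(1+\log(\tau/\ell))\right)\ge\Upsilon_+/\tau.
$$
Moreover, $\bar u\ge\Upsilon_+\ge\bar u-F^{-1}(G_+)\ge c_0\Lambda(F^{-1}(G_+))$.
By \eqref{size}, each of $\Upsilon_\pm$ lies between $\ell^{C\delta}\hr^{-\beta}$ and $\ell^{-C\delta}\hr^{-\beta}$ in its domain.
Applying the maximum principle first for $t\le0$ and then for $t\ge0$, we obtain (iii).

Finally, we show by induction on $j\ge1$ that $\e^j\partial_\e^jH=O(\ell^{-C\delta}\hr^{-\beta})$ in $\calQ$.
This holds for $t\le-\ell_+$ by Step 1, and it is clear on $|x|=r_1$.
By (ii), \eqref{size} and the induction hypothesis, the terms \eqref{Faa} multiplied by $\e^j$ are $O(\ell^{-C\delta}\hr^{-\beta-1})$.
So the claim follows from (iii).
Remark~\ref{R1} with $r=\hr$ now gives (iv).
\end{proof}

Since $H$ does not depend on $\delta$, it follows from (ii) and \eqref{size} that
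\begin{equation}\label{FH}
F(H)=\hr^{1+o(1)},\qquad\Lambda(H)=\hr^{-\beta+o(1)}\qquad\text{as}\ \hr\to0.
\end{equation}

\section{{\bf Approximate solutions}}
Let $\gamma$ be as in Theorem~\ref{T1}. We fix positive integers $m,k$ with
$$
\frac km=\mu\gamma,\qquad\gamma<2-\frac2m.
$$
For $x=(\bar x,z)\in\R^d\times\R^{N-d}$ and $t<0$, we put
$$
\xi=|z|^2,\qquad\theta=t+\xi^m,\qquad\e=\xi^k,\qquad\text{so that}\quad\ell=\xi^{m\gamma}.
$$
From now on, $H$ stands for $H(\bar x,\theta,\xi^k)$. The objects $S$, $\rho$, $\hr$, $\tau$, $\calL$ and $\calH_\sigma$ are formed with $(\bar x,\theta)$ in place of $(x,t)$.
On functions of $(\bar x,\theta,\xi)$, we have $\partial_t=\partial_\theta$ and
\begin{equation}\label{Dz}
\Delta_z=4\xi\calT^2+2(N-d)\calT,\qquad\calT=\partial_\xi+m\xi^{m-1}\partial_\theta.
\end{equation}
Let $\calE[U]=\partial_tU-\Delta_{\bar x}U-\Delta_zU-f(U)$. Then $\calE[H]=-\Delta_zH$, and
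\begin{equation}\label{step}
\begin{split}
\calE[H+P+W]&=\calE[H+P]+\calL W-\Delta_zW\\
&\quad-W\int_0^1\left(f'(H+P+sW)-f'(H)\right)\di s.
\end{split}
\end{equation}
The goal of this section is the following.
\begin{proposition}\label{S4P1}
For every $M>0$ there is a smooth function $U(x,t)$, defined for $t<0$ near the origin, such that, as $(x,t)\to(0,0)$,
$$
\calE[U]=O\left((|x|^2+|t|)^M\right)\quad\text{and}\quad U-H=o(\Lambda(H)).
$$
\end{proposition}
Let
$$
b=\frac1{m\gamma}=\frac\mu k,\qquad\nu_0=(2m-1)b-1.
$$
Then $\xi=\ell^b$ and $0<\nu_0<1$. The positivity of $\nu_0$ is where $\gamma<2$ enters.
We fix $\nu\in(0,\nu_0)$ such that none of the numbers $\beta+bj-n\nu$, with integers $j\ge0$ and $n\ge1$, is an eigenvalue of $\calA_d$.
This excludes only countably many $\nu$.

\subsection{Before the peak}
\begin{lemma}\label{S4L1}
For every $M>0$ and every small $\delta>0$, there is a polynomial
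$$
P=\sum_{j<K}c_j(\bar x,\theta)\xi^j,\qquad c_j\in\calH_{\nu-\beta-bj},
$$
such that $\calE[H+P]=O(\rho^M)$ in the region $\{\theta<-\ell_+\}$, near the origin.
\end{lemma}
\begin{proof}
In this region $\ell\le\rho^{1+\delta}$, that is,
\begin{equation}\label{gain}
\xi\rho^{-b}\le\rho^{b\delta}.
\end{equation}
We say that a function $g(\bar x,\theta,\xi)$ on the region has \emph{order} $\sigma$ if
$$
\partial_\xi^j\partial_\theta^i\nabla_{\bar x}^lg=O^*(\rho^{\sigma-bj-i-l/2})\quad\text{for all}\ i,j,l\ge0.
$$
Orders add under multiplication, and $\xi$ has order $b$.
The $j$th Taylor coefficient at $\xi=0$ of a function of order $\sigma$ belongs to $\calH_{\sigma-bj}$. Conversely, a polynomial in $\xi$ with such coefficients has order $\sigma$.
We use three facts.
\begin{itemize}
\item $H$ has order $-\beta$. This follows from Proposition~\ref{S3P1}~(i), since $bk=\mu$.
\item If $g$ has order $\sigma$, then $\Delta_zg$ has order $\sigma+\nu-1$. Indeed, $mb<1$, so $\calT$ changes the order by $(m-1)b-1$. By \eqref{Dz}, $\Delta_z$ changes it by $\nu_0-1$.
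\item If $P$ has order $\nu-\beta$, then $f^{(i)}(H+P)$ has order $(i-1)\beta-1$, by \eqref{size} and \eqref{pert}. Hence $f'(H+P)-f'(H)$ has order $\nu-1$, and $\calE[H+P]$ has order $\nu-\beta-1$.
\end{itemize}

Fix $K$, and let $[g]$ be the Taylor polynomial of $g$ in $\xi$ of degree $K-1$.
We construct polynomials $P_n$, of degree less than $K$ and of order $\nu-\beta$, such that $[\calE[H+P_n]]$ has order $n\nu-\beta-1$.
We start with $P_1=0$.
Given $P_n$, we look for $W=\sum_{j<K}W_j\xi^j$ with $[\calL W]=-[\calE[H+P_n]]$. This is the triangular system
$$
\left(\partial_\theta-\Delta_{\bar x}-f'(S)\right)W_j=-e_j+\sum_{i=1}^jv_iW_{j-i},\qquad0\le j<K,
$$
where $e_j\in\calH_{n\nu-\beta-1-bj}$ and $v_i\in\calH_{-1-bi}$ are the Taylor coefficients of $\calE[H+P_n]$ and $f'(H)$.
By Lemma~\ref{S3L1}~(ii) and the choice of $\nu$, it has a solution with $W_j\in\calH_{n\nu-\beta-bj}$.
Then $W$ has order $n\nu-\beta$, and the last two terms of \eqref{step} have order $(n+1)\nu-\beta-1$.
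Thus $P_{n+1}=P_n+W$ has the required property.

By Taylor's formula,
$$
\calE[H+P_n]=O^*(\rho^{n\nu-\beta-1})+O^*(\rho^{\nu-\beta-1})\,(\xi\rho^{-b})^K.
$$
In view of \eqref{gain}, this is $O(\rho^M)$ if $K$ and $n$ are large.
\end{proof}

\subsection{Across the peak}
\begin{proof}[Proof of Proposition~\ref{S4P1}]
Let $\vartheta=\xi^{m\nu}$. Fix an integer $J$ such that $\vartheta^J\ell^{-\beta-2}\le\xi^M$ for small $\xi$.
The parameter $\delta$ will be chosen small depending on $J$. In particular, $\delta<1/2$ and $\ell_+\le\xi^m$.
Let $P$ be given by Lemma~\ref{S4L1}.

The coefficients of $P$ are singular at $\rho=0$ and undefined for $\theta\ge0$, so we first reflect them in time.
Take a smooth function $\zeta\ge1$ on $\R$ with $\zeta(s)=|s|$ for $|s|\ge2$, and put
$$
\tilde P=P\left(\bar x,-\ell_+\zeta(\theta/\ell_+),\xi\right)
$$
for $\xi>0$, and $\tilde P=P$ for $\xi=0$.
Then $\tilde P=P$ for $\theta\le-2\ell_+$.
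Since $\xi\le(\rho+\ell_+)^b$, we have $\tilde P=O^*((\rho+\ell_+)^{\nu-\beta})$. This is $o(\Lambda(H))$ by \eqref{FH}, because $\hr\le\rho+\ell_+\le2\hr^{1/2}$.

It remains to correct $H+\tilde P$ in the window $-4\ell_+<\theta<\xi^m$, $\xi>0$. There $\ell\le\tau\le5\xi^m$.
For a positive function $h$ on the window, we write $g\prec h$ if, near the origin,
$$
\xi^j\tau^{i+l/2}\,\partial_\xi^j\partial_\theta^i\nabla_{\bar x}^lg=O(\ell^{-C\delta}h)\quad\text{for all}\ i,j,l\ge0.
$$
This relation is compatible with products.
By Proposition~\ref{S3P1}~(iv) and the bounds on the $c_j$,
\begin{equation}\label{prec1}
H\prec\hr^{-\beta},\qquad\tilde P\prec\hr^{\nu-\beta},\qquad(\partial_\theta-\Delta_{\bar x})\tilde P\prec\hr^{\nu-\beta-1}.
\end{equation}
Although the degree of $P$ depends on $\delta$, the constants in the exponents here do not, again because $\xi\le(\rho+\ell_+)^b$.
By \eqref{size} and \eqref{pert},
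\begin{equation}\label{prec2}
f^{(i)}(H+g)\prec\hr^{(i-1)\beta-1}\quad\text{if}\quad g\prec\hr^{-\beta}\ \text{and}\ g=o(\Lambda(H)).
\end{equation}
If $g\prec h$, then $\calT g\prec\xi^{m-1}\tau^{-1}h$, and hence $\Delta_zg\prec\xi^{2m-1}\tau^{-2}h$.
Since $\xi^{2m-1}/\tau\le\ell^{\nu_0}\le\vartheta$ and $\hr^{\nu-1}\le\tau^{\nu-1}$, we obtain
\begin{equation}\label{prec3}
\Delta_zg\prec\vartheta\tau^{-1}h\quad\text{if}\ g\prec h,\qquad\text{and}\qquad\hr^{\nu-1}\le C\vartheta\tau^{-1}.
\end{equation}

Let $\chi$ be a smooth function of $\theta/\ell_+$ that equals $0$ for $\theta\le-3\ell_+$ and $1$ for $\theta\ge-2\ell_+$.
For $1\le n\le J$, we construct functions $R_n\prec\vartheta\hr^{-\beta}$, vanishing for $\theta\le-3\ell_+$, such that
\begin{equation}\label{gn}
g_n=\calE[H+\tilde P+R_n]-(1-\chi)\calE[H+\tilde P]\prec\vartheta^n\tau^{-1}\hr^{-\beta}.
\end{equation}
By \eqref{prec1}--\eqref{prec3}, we can take $R_1=0$.

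Suppose that $R_n$ is given. Note that $g_n=0$ for $\theta\le-3\ell_+$.
For each $\xi$, solve $\calL W=-g_n$ forward in $\theta$ on a small fixed ball in $\bar x$, with zero lateral data and $W=0$ for $\theta\le-3\ell_+$.
Proposition~\ref{S3P1}~(iii) gives $W=O(\ell^{-C\delta}\vartheta^n\hr^{-\beta})$.
Next we apply $(\xi\partial_\xi)^j$ to the equation. Since $f'(H)\prec\tau^{-1}$, the same estimate and induction on $j$ give this bound for $(\xi\partial_\xi)^jW$ as well.
By Remark~\ref{R1} with $r=\tau$, we conclude that $W\prec\vartheta^n\hr^{-\beta}$ on a smaller ball.

If $\delta$ is small, then $R_n$ and $W$ are $o(\Lambda(H))$, because $\Lambda(H)\ge\ell^{C\delta}\hr^{-\beta}$ and $\vartheta$ is a fixed positive power of $\ell$.
We use \eqref{step} with $\tilde P+R_n$ in place of $P$.
By \eqref{prec1}--\eqref{prec3}, the integral in \eqref{step} is $\prec\hr^{\nu-1}+\vartheta\hr^{-1}\le C\vartheta\tau^{-1}$, and $\Delta_zW\prec\vartheta^{n+1}\tau^{-1}\hr^{-\beta}$.
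Thus $R_{n+1}=R_n+W$ satisfies \eqref{gn} with $n+1$ in place of $n$.
The $J$ steps impose finitely many smallness conditions on $\delta$, involving only constants that are independent of $\delta$. We fix $\delta$ accordingly.

Let $U=H+\tilde P+R_J$, where $R_J$ is extended by zero.
Near each point with $z=0$ and $t<0$ we have $U=H+P$, so $U$ is smooth.
By \eqref{gn} and Lemma~\ref{S4L1},
$$
\calE[U]=O(\rho^M)+O(\ell^{-C\delta}\vartheta^J\ell^{-\beta-1})=O(\rho^M+\xi^M),
$$
where we also required $C\delta\le1$.
Since $\rho+\xi\le2(|x|^2+|t|)$, the proposition follows.
\end{proof}

\section{{\bf Type II blow-up}}
\begin{proof}[Proof of Theorem~\ref{T1}]
We apply Proposition~\ref{S2P1} with $n=N$.

\emph{Step 1: a barrier near the origin.}
Let
$$
\Theta=\left(\theta^2+|x|^{8m-6}\right)^{1/2},\qquad Q=\Theta-\theta.
$$
Both functions are smooth and positive for $t<0$. Near the origin they satisfy
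\begin{equation}\label{Theta}
|x|^{4m-3}\le\Theta\le|t|+2|x|^{2m},\qquad c(|x|^2+|t|)^{4m}\le Q\le2\Theta.
\end{equation}
The lower bound for $Q$ follows from $Q\ge-\theta\ge|t|/2$ if $|t|\ge2|x|^2$, and from $Q(\Theta+\theta)=|x|^{8m-6}$ otherwise.
Since $\ell=|z|^{2m\gamma}$ and $2m\gamma<4m-4$, Proposition~\ref{S3P1}~(ii) gives a constant $A_0$ such that
\begin{equation}\label{A0}
\frac{2q}{F(H)}\le\frac{A_0}{\Theta}\quad\text{near the origin}.
\end{equation}
Let $A=A_0+2$. Choose $M\ge4m(A+1)$ such that $A-M$ is not an eigenvalue of $\calA_N$, and let $U$ be given by Proposition~\ref{S4P1}. We define
$$
\Psi_0=Q^{-A}(|x|^2+|t|)^M.
$$
By \eqref{Theta} and \eqref{A0}, $\Psi_0\le C\Theta\le CF(H)=o(\Lambda(H))$.
Hence \eqref{pert} shows that, uniformly for $|\psi|\le\Psi_0$,
\begin{equation}\label{close}
\frac{F(U+\psi)}{F(H)}\to1\ \ \text{as}\ (x,t)\to(0,0),\qquad 0<f'(U+\psi)\le\frac{A_0}\Theta\ \ \text{near the origin}.
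\end{equation}

Regard $\log Q$ as a function of $\theta$ and $\log|x|$.
Its first derivatives are $-1/\Theta$ and $(4m-3)(1+\theta/\Theta)$. Its second derivatives are $O(\Theta^{-2})$, $O(\Theta^{-1})$ and $O(1)$, according to whether two, one or none of them are taken in $\theta$.
Therefore
\begin{gather*}
\partial_t\log\Psi_0\ge\frac A\Theta-\frac M{|x|^2},\\
|\nabla\log\Psi_0|^2+|\Delta\log\Psi_0|\le C\left(\frac{|z|^{4m-2}}{\Theta^2}+\frac{|z|^{2m-2}}\Theta+\frac1{|x|^2}\right).
\end{gather*}
By \eqref{Theta}, each term in the last parentheses is at most $C(|x|+R^{-2})/\Theta$ when $|Y|\ge R$.
Taking $R$ large, we obtain
\begin{equation}\label{super}
\partial_t\Psi_0-\Delta\Psi_0\ge\frac{A_0+1}{\Theta}\Psi_0\quad\text{for}\ |Y|\ge R,\ \text{near the origin}.
\end{equation}
Moreover,
\begin{equation}\label{err}
|\calE[U]|\le CQ^A\Psi_0\le\frac{\Psi_0}{3\Theta}\quad\text{near the origin}.
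\end{equation}

\emph{Step 2: localization.}
Fix $r_2>0$ so small that $\{|x|\le3r_2\}\subset\Omega$ and that the above estimates hold in this ball for small $|t|$.
Let $\chi(x)\in[0,1]$ be smooth, equal to $1$ for $|x|\le r_2$ and to $0$ for $|x|\ge2r_2$. We set
$$
\Psi=e^{Lt}(\chi\Psi_0+1-\chi),\qquad\calN=f(\chi U+\psi)+\Delta(\chi U)-\partial_t(\chi U),\qquad\omega(r)=r^{M-A},
$$
and consider only small $|t|\le1/L$.

For $|x|\le r_2$, we have $\calN=f(U+\psi)-f(U)-\calE[U]$.
By \eqref{close} and \eqref{err}, $|\calN|\le(A_0+1)\Psi/\Theta$ for $|\psi|\le\Psi$. Thus (a) follows there from \eqref{super}.
For $r_2/2\le|x|\le3r_2$, the functions $U$ and $\partial_tU-\Delta U$ are bounded up to $t=0$. So $\nabla U$ is bounded on the support of $\nabla\chi$.
It follows that for $|x|\ge r_2$ we have $|\calN|\le C$ and $\partial_t\Psi-\Delta\Psi\ge cL-C$, with constants independent of $L$.
Hence (a) holds in all of $\Omega$ if $L$ is large.

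If $|x|\le r_2$ and $|z|^{2m}\le|t|/2$, then $\Theta\ge|t|/2$ and $Q\ge|t|$. Hence $|t\calN|\le C\Psi\le C\omega(|t|)\langle Y\rangle^{2M}$.
At all other points, $|Y|\ge c|t|^{-1/4}$, and $\Psi$ and $\calN$ are bounded.
For bounded $Y$ we have $Q/|t|\to2$. This proves (b).

For bounded $Y$ we also have $\theta/t\to1$ and $\ell_+\le\xi^m=o(|t|)$.
By \eqref{close}, Proposition~\ref{S3P1}~(i) and Lemma~\ref{S3L1}~(i),
\begin{equation}\label{tangent}
\frac{F(U+\psi)}{|t|}\to e^{-w(|\bar Y|)}\quad\text{as}\ t\to0,\ \text{uniformly for}\ |\psi|\le\Psi.
\end{equation}
Thus $|t|f'(U+\psi)\to V(Y)$. Since $\calE[U]=O(|t|^M)$ there, (c) holds.

\emph{Step 3: conclusion.}
For small $T>0$, let $\psi$ be given by Proposition~\ref{S2P1}.
Then $u=\chi U+\psi$ solves $\partial_tu=\Delta u+f(u)$ in $\Omega\times(-T,0)$ and vanishes on $\partial\Omega$.
Its initial value belongs to $C_c^\infty(\Omega)$. It is nonnegative, because $U>0$, and $U+\psi$ is large on the support of $\psi(\cdot,-T)$.
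As $f\ge0$, the solution is positive for $t>-T$.

By \eqref{Theta}--\eqref{close}, $u$ is bounded outside every neighborhood of $x=0$, and $F(u)/F(H)\to1$ as $(x,t)\to(0,0)$.
Let $\delta>0$ now be arbitrarily small.
Since $|t|\le|\theta|+\xi^m$, Proposition~\ref{S3P1}~(ii) gives, near the origin,
$$
F(H)\ge c\left(|\theta|+\xi^{m\gamma(1+\delta)}\right)\ge c'|t|^{\gamma(1+\delta)}.
$$
At the points with $\bar x=0$ and $|z|^{2m}=|t|$, we have $\rho=0$ and $\ell=|t|^\gamma$, so that $F(H)\le C_0|t|^{\gamma(1-\delta)}$.
Therefore $F(\|u(t)\|_{L^\infty(\Omega)})=|t|^{\gamma+o(1)}$.
After a translation in time, this is \eqref{rate}. The last assertion of the theorem is \eqref{tangent}.
\end{proof}

\section{{\bf Examples}}
\begin{lemma}\label{S6L1}
Let $g$ be smooth for large $u$, and suppose that, as $u\to\infty$,
\begin{equation}\label{g}
g'>0,\qquad g''=o(g'^2),\qquad g^{(j)}=O(g'^j)\quad(j\ge3).
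\end{equation}
Then $f=e^g$ satisfies \eqref{f}--\eqref{fj} with $q=1$. Moreover, $e^g$ itself satisfies \eqref{g}.
\end{lemma}
\begin{proof}
We have $f'=g'f$, $f''=(1+o(1))g'^2f$ and $f^{(j)}=O(g'^jf)$.
Since $(1/g')'\to0$, we have $ug'(u)\to\infty$. So $f$ grows faster than every power, and $F<\infty$.
This proves the first assertion.
The second follows from $f^{(j)}/f'^j=O(f^{1-j})\to0$ for $j\ge2$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{C1} and \ref{C2}]
The functions $g(u)=u$ and $g(u)=(u+1)^p$ satisfy \eqref{g}.
By Lemma~\ref{S6L1} and induction, all the functions \eqref{model} satisfy \eqref{f}--\eqref{fj} with $q=1$. They therefore share the same $\mu$.
Since $f=F^{-1+o(1)}$ by \eqref{size}, Corollary~\ref{C1} follows from \eqref{rate}.

For $f(u)=u^p$ or $(u+1)^p$, conditions \eqref{f}--\eqref{fj} hold with $q=p/(p-1)$.
For $N\ge4$, \eqref{range} is then equivalent to $p>\frac{N+1}{N-3}$.
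Since $F(u)\asymp u^{1-p}$ for large $u$, we obtain Corollary~\ref{C2}.
\end{proof}

\begin{example}
Let $\alpha\in\R$.
By Lemma~\ref{S6L1}, Theorem~\ref{T1} applies in every dimension $N\ge4$ to
$$
e^u(u+1)^\alpha,\qquad(u+1)^{u+1},\qquad\exp((u+1)^p)\quad(p>0),
$$
and to their iterated exponentials.
For $p>\frac{N+1}{N-3}$ it also applies to $u+u^p$ and $u^p(\log(u+e))^\alpha$, for which $uf'/f\to p$, $u^2f''/f\to p(p-1)$ and $f^{(j)}=O(f/u^j)$.
\end{example}

\end{document}
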